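\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{hypo}[theo]{Hypothesis}
\newtheorem{rems}[theo]{Remarks}
\numberwithin{equation}{section}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator*{\res}{res}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\Ad}{\boldsymbol A}
\newcommand{\x}{\mathbf x}
\newcommand{\N}{\mathrm N}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
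\newcommand{\fA}{\mathfrak A}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\UU}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\ve}{\varepsilon}

\title{Manin's conjecture for Ch\^atelet surfaces of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The conjecture of Manin and Peyre is proved, over any number field $k$, for the standard minimal conic bundle model of
\[y^2-az^2=f(x),\]
where $a$ is not a square and $f$ is a separable polynomial of any degree $\ge3$ with at most two roots outside $k$. The error term is $O(B(\log\log B)^2)$. If $f$ is totally reducible, we obtain a secondary term and save a power of $B$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

De la Bret\`eche, Browning and Peyre \cite{BBP} counted the rational points of height at most $B$ on the Ch\^atelet surfaces $y^2+z^2=f(x)$ over $\QQ$ for which $f$ is a totally reducible cubic. They found $CB\log B+O(B(\log B)^{0.972})$, with the constant predicted by Peyre. Our aim is to prove such a formula with no bound on the degree of $f$. We work over any number field $k$, with the surfaces
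\[y^2-az^2=f(x),\]
where $a$ is not a square and $f$ is a product of any number of linear factors and at most one quadratic factor, irreducible over $k(\sqrt a)$. Theorem~\ref{main} gives the expected formula with error $O(B(\log\log B)^2)$. When all the factors are linear it gives $CB\log B+C'B+O(B^{1-\delta})$.

For $k=\QQ$, $a=-1$ and $\deg f\le4$, the other factorisation types were treated by de la Bret\`eche and Browning \cite{BB}, de la Bret\`eche and Tenenbaum \cite{BTe} and Destagnol \cite{De}. Woo \cite{Wo} then obtained an asymptotic formula for all $a$ and all $f$ of degree $3$ or $4$ over $\QQ$. These works save a power of $\log B$. They use the level of distribution of a binary form, which falls short in higher degree. A power saving for the related divisor sum over $u^4+v^4$ is due to Leung and Pandey \cite{LP}. For general conic bundles, Frei, Loughran and Sofos \cite{FLS} prove the predicted lower bound when the non-split fibres have total degree at most $3$. When there are many degenerate fibres, all rational, weak approximation was studied by Browning, Matthiesen and Skorobogatov \cite{BMS}, by means of Matthiesen's work on linear correlations \cite{Ma}; see Kai \cite{Kai} for number fields. That method rests on the inverse theorem for the Gowers norms.

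We use no inverse theorem. We show that a multiple correlation sequence has nearly the same average on the multiples of most primes of size $P$ as on all integers, with a polynomial error in $P$. In a sum over factorisations one can then move a prime from one factor to the other. This changes the value of a character but hardly changes the sum, which must therefore be small. The principle descends from Elliott's dual Tur\'an--Kubilius inequality \cite[ch.~4]{El}, and is related to Tao's use of dilations \cite{Ta}. The control of correlation sequences by Gowers norms comes from Bergelson's induction \cite{Be}; compare \cite{Fr}. The quadratic factor is removed by a bilinear argument in a quadratic extension, an idea of Frantzikinakis and Host \cite{FH} which also appears in \cite{GS}.

Section~\ref{s.geom} describes the surfaces and section~\ref{s.result} states the theorem. Section~\ref{s.form} reduces the problem to sums $\UU(\mu)$. The exchange of primes is carried out in section~\ref{s.exch}. We bound $\UU(\mu)$ in section~\ref{s.upper} and evaluate it in section~\ref{s.asymp}. The last two sections complete the count and identify the constant.

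\subsection*{Notation and conventions}
The field $k$ has degree $d$, ring of integers $\fo$, adeles $\Ad$ and zeta function $\zeta$, and $k_\infty=k\otimes\RR$. The absolute values $|\cdot|_v$ satisfy the product formula, $\|\cdot\|_v$ is the maximum norm, and $q_v$ is the norm of a finite place. Haar measures give volume $1$ to each $\fo_v$ and to $\Ad/k$. We write $\N$ for the absolute norm, $\tau$ for the number of ideal divisors, and $|n|$ for the largest modulus of a conjugate of $n$.

An element is \emph{balanced} if its conjugates have comparable moduli. In a fixed field of degree $j$, every ideal $\fa$ is a balanced multiple of one of finitely many ideals. It therefore has a basis of size $O(\N\fa^{1/j})$, and contains $O(Z^j/\N\fa)$ elements with $0<|n|\le Z$.

The letters $A$ and $\delta$ denote a large and a small positive constant, which may change at each occurrence. Like all implied constants, they may depend on the surface and the height.

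\section{Ch\^atelet surfaces of arbitrary degree}\label{s.geom}

Let $a\in\fo$ be a non-square and put $K=k(\sqrt a)$. Let $y\mapsto\bar y$ be the conjugation of $K/k$, and $\eta$ the associated quadratic character.

\begin{hypo}\label{hyp}
$F=QL_1\cdots L_r$ is a separable binary form of degree $2m\ge4$, whose factors have coefficients in $\fo$. The $L_i$ are linear. Either $Q=1$, or $Q$ is quadratic and irreducible over $K$.
\end{hypo}

One gets $F$ from $f$ by homogenising to even degree and clearing denominators with a square. A quadratic factor which is irreducible over $k$ but splits over $K$ is a constant times a norm, and can be removed by a birational change of variables.

Put $F_i=L_i$ and $F_0=Q$. The index $i$ runs through $\{0,\dots,r\}$, with $0$ omitted if $Q=1$. Let $k_i$ be the field defined by $F_i$, and let $\eta_i=\eta\circ\N_{k_i/k}$, a non-trivial character. For a set $J$ of indices put $F_J=\prod_{i\in J}F_i$. Let $\mathcal J$ be the group, under symmetric difference, of those $J$ for which $\deg F_J$ is even.

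Write $y=y_1+y_2\sqrt a$. We define $S$ as the quotient of
\begin{equation}\label{torsor}
y\bar y=t^2F(\x),\qquad \x\ne0,\quad(y_1,y_2,t)\neq0,
\end{equation}
by the action $(\x,y,t)\mapsto(\mu\x,\lambda\mu^my,\lambda t)$ of $\mathbf G_m^2$. It is a smooth projective surface, with a conic bundle $\pi:S\to\PP^1$ given by $\x$. The divisor $E$ defined by $t=0$ consists of two disjoint conjugate sections. Hence every rational point is represented by a pair $(\x,y)$ with $y\bar y=F(\x)$. Exactly $r$ rational points have $F(\x)=0$.

\begin{lemma}\label{geom}
Let $D$ be the class of a fibre of $\pi$.
\begin{enumerate}
\item[(a)] The classes $E,D$ form a basis of $\Pic S$ and generate the effective cone, and $\omega_S^{-1}=E+2D$.
\item[(b)] One has $L(s,\Pic\overline S)=\zeta(s)^2\prod_iL(s,\eta_i)$.
\item[(c)] The group $\Br S/\Br k$ has order $\frac12\sharp\mathcal J$, and consists of the classes of the algebras $(a,F_J(x,1))$ for $J\in\mathcal J$.
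\end{enumerate}
\end{lemma}
\begin{proof}
The closed fibres of $\pi$ are integral, and the generic fibre is a conic without rational point. This gives the basis. The coordinate $y_1$ has class $E+mD$ and does not vanish on $E$, so $E^2=-2m$. As $E$ is irreducible and $D^2=0$, both classes are extremal. Adjunction gives the anticanonical class. The space $\Pic\overline S\otimes\QQ$ has a basis consisting of $E$, $D$ and the differences of the two components of each degenerate fibre, whence (b). Part (c) is the usual computation by residues; see \cite[\S11.3]{CTS}.
\end{proof}

\section{Points of bounded height}\label{s.result}

\begin{nota}
We allow any anticanonical height $H=\prod_vH_v$ with
\[H_v(\x,y)=\max\bigl(\|\x\|_v^2,\|\x\|_v^{2-m}\|y\|_v\bigr)e^{\varphi_v}.\]
Here $\varphi_v$ is a real function on $S(k_v)$ which is Lipschitz for infinite $v$, locally constant for finite $v$, and zero for almost all $v$. Put
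\[N_{S,H}(B)=\sharp\{P\in S(k):H(P)\le B\}.\]

For $c\in k_v^*$ let $\nu_v$ be the Leray measure $dy_1\,dy_2/d(y\bar y)$ on the conic $C_c:y\bar y=c$. Multiplication by $z\in(K\otimes k_v)^*$ maps $C_c$ to $C_{cz\bar z}$ and preserves these measures. In the chart $\x=(x,1)$, the local Tamagawa measure of \cite{Pe1} is
\[\omega_v=H_v(\x,y)^{-1}d\nu_v(y)\,dx.\]
For a large finite set of places $\Sigma$, a superscript $\Sigma$ removes the Euler factors in $\Sigma$, and we put $\varrho=\res_{s=1}\zeta^\Sigma(s)$. By lemma~\ref{geom}(b), the global measure is
\begin{equation}\label{tam}
\omega_H=\varrho^2\prod_iL^\Sigma(1,\eta_i)\prod_{v\in\Sigma}\omega_v\prod_{v\notin\Sigma}\frac{\omega_v}{\zeta_v(1)^2\prod_iL_v(1,\eta_i)}.
\end{equation}
The constant predicted in \cite{Pe2} is
\[C_H(S)=\alpha(S)\beta(S)\,\omega_H(S(\Ad)^{\Br}).\]
By lemma~\ref{geom} we have $\beta(S)=\frac12\sharp\mathcal J$ and $\alpha(S)=\int_{u,v\ge0}e^{-u-2v}du\,dv=\frac12$.\footnote{The value $1$ is printed for $\alpha(S)$ in the arXiv version of \cite[\S3]{BBP}.} The constant is positive, since $S(k)\ne\emptyset$.
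\end{nota}

\begin{theo}\label{main}
Let $k$ be a number field, let $F$ satisfy hypothesis~\ref{hyp}, and let $S$ and $H$ be as above. Then
\[N_{S,H}(B)=C_H(S)B\log B+O\bigl(B(\log\log B)^2\bigr)\]
as $B\to\infty$. If $Q=1$, there are $C'\in\RR$ and $\delta>0$ such that
\[N_{S,H}(B)=C_H(S)B\log B+C'B+O(B^{1-\delta}).\]
\end{theo}

\begin{rems}
(i) The surfaces and the height of \cite{BBP} are included, with $k=\QQ$, $a=-1$, $m=2$ and $Q=1$.

(ii) The surface has $2m$ degenerate geometric fibres, and $\omega_S^2=8-2m$. For $m\ge3$ its anticanonical class is big but not nef.

(iii) One would like the asymptotic formula for every separable $F$. It would imply that the Brauer--Manin obstruction is the only obstruction to the Hasse principle on all such surfaces, which is open. We do not reach this, nor a power saving when $Q\neq1$.
\end{rems}

\section{Reduction to a divisor sum}\label{s.form}

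We count fibre by fibre, as in \cite{Br} and \cite{FLS}, and apply on each fibre the Poisson formula of Batyrev and Tschinkel \cite{BT}. The non-trivial characters correspond to the cusp forms met in \cite{Wo}.

\subsection{Characters}
The torus $T:u\bar u=1$ acts on $S$ by $y\mapsto uy$. The finite part of the height is invariant under a compact open subgroup $U$ of the finite adelic points of $T$. The compact Lie group $T(\Ad)/T(k)U$ has a finitely generated dual $\Xi$.

Fix generators of $\Xi$ and extend each to a unitary idele class character of $K$. Write each $\xi\in\Xi$ as a shortest word in the generators, and use this word to extend $\xi$. Let $|\xi|$ be one plus the length of the word. Put
\[\psi(z)=\xi(z/\bar z).\]
This idele class character of $K$ is trivial on $\Ad^*$, and $\xi\mapsto\psi$ is injective by Hilbert's theorem 90. So $L(s,\psi)$ is entire for $\xi\neq1$. Its analytic conductor is $O(|\xi|^A)$.

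If $Q\ne1$, put $M=k_0$. Fix a $k$-linear isomorphism $\iota:k^2\to M$ with $\iota(\fo^2)\subset\fo_M$ and $Q=c_Q\N_{M/k}\circ\iota$.

We now fix $\Sigma$, containing the infinite places, such that the ring $\fo_\Sigma$ of $\Sigma$-integers is principal and the following hold for $v\notin\Sigma$:
\begin{itemize}
\item $q_v>4m$, $2a$ is a unit, $\varphi_v=0$, and $F$ is separable modulo $v$;
\item all the $\xi$ are unramified above $v$;
\item if $Q\neq1$, then $c_Q$ is a unit, $M/k$ is unramified, and $\iota(\fo_v^2)=\fo_M\otimes\fo_v$.
\end{itemize}
A vector in $\fo_\Sigma^2$ is \emph{primitive} if its coordinates generate $\fo_\Sigma$. A starred sum runs over primitive vectors with $F(\x)\ne0$. Multiplicative functions of ideals are supported on the integral ideals prime to $\Sigma$. We evaluate them at $n\in k^*$ through the part $(n)'$ of $n\fo$ prime to $\Sigma$. From now on $\frac34\le\sigma=\Re s\le2$.

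\subsection{The fibres}
Put
\[I_v(\x)=\int_{C_{F(\x)}(k_v)}H_v(\x,y)^{-s}\xi_v(y)\,d\nu_v(y),\qquad
\lambda(\fn)=\sum_{\N_{K/k}\fA=\fn}\xi(\fA).\]

\begin{lemma}\label{local}
There is a multiplicative function $\gamma$, holomorphic in $s$, with the following properties. It is supported on squarefree products of primes which split in $K$, and $\gamma(v)\ll q_v^{-3/4}$. If $h=\gamma*\lambda$, then for $v\notin\Sigma$ and $\|\x\|_v=1$ we have
\[L_v(1,\eta)I_v(\x)=\frac{L_v(s,\psi)}{\zeta_v(2s)}\,h_v(F(\x)),\]
where $h_v(c)=h(v^e)$ if $c$ has valuation $e$.
\end{lemma}
\begin{proof}
Each orbit of $T(\fo_v)$ has measure $L_v(1,\eta)^{-1}$. Let $e$ be the valuation of $F(\x)$. If $v$ is inert, the left side is $\lambda(v^e)$ and $L_v(s,\psi)=\zeta_v(2s)$.

If $v=\fP\bar\fP$, put $b=\xi(\fP)$, $c=\xi(\bar\fP)$ and $z=q_v^{-s}$. Summing over the valuation of $y$ at $\fP$, we find that the left side is
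\[a_e=\lambda(v^e)+\sum_{j\ge1}z^j\bigl(b^{e+j}c^{-j}+c^{e+j}b^{-j}\bigr).\]
Thus $a_0=(1-z^2)(1-zb/c)^{-1}(1-zc/b)^{-1}$, as required. The sequences $a_e$ and $\lambda(v^e)$ both satisfy the recurrence with characteristic roots $b,c$. Hence $a_e=a_0(\lambda(v^e)+\gamma(v)\lambda(v^{e-1}))$, with $\gamma(v)=a_1/a_0-b-c\ll|z|$.
\end{proof}

It follows that $\gamma(\fb)\ll\N\fb^{-1/2}$. Moreover $|h|\le h^+$ for a multiplicative function $h^+$, independent of $s$ and $\xi$, with
\[h^+(v)=1+\eta(v)+O(q_v^{-3/4}),\qquad h^+(v^e)\le(e+1)^A.\]

Put $k_\Sigma=\prod_{v\in\Sigma}k_v$ and $I=\prod_{v\in\Sigma}I_v$, and define $|\cdot|_\Sigma$ and $\eta_\Sigma$ likewise. For $\mu\in k_\Sigma^*$ we have
\begin{equation}\label{homog}
I(\mu\x)=|\mu|_\Sigma^{-2s}\xi(\mu)^mI(\x).
\end{equation}
On compact subsets of $\prod_{v\in\Sigma}(k_v^2\setminus0)$ we also have
\begin{equation}\label{logs}
I(\x)\ll\Phi^+(\x):=\prod_{v\in\Sigma}\log\bigl(2+|F(\x)|_v^{-1}\bigr).
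\end{equation}
Indeed the conic $C_c$ has bounded measure at a non-split place, while at a split place one integrates $\max(1,|u|_v,|c/u|_v)^{-\sigma}$ against $du/|u|_v$.

For $0<\ve\le1$ let $\kappa_\ve$ be a smooth probability density on $T(k_\infty)$, obtained by shrinking a fixed bump function by the factor $\ve$ in exponential coordinates. If the bump has small enough support, then $e^{-\ve}\le H(uP)/H(P)\le e^\ve$ whenever $\kappa_\ve(u)\neq0$. Put $\hat\kappa_\ve(\xi)=\int\kappa_\ve\bar\xi$. The differential of $\xi$ has size comparable to $|\xi|$ when $|\xi|$ is large. Integration by parts therefore gives, for each fixed $C$,
\begin{equation}\label{decay}
\sum_\xi|\hat\kappa_\ve(\xi)|\,|\xi|^C\ll\ve^{-A}.
\end{equation}

\begin{lemma}\label{poisson}
Let $x\in\PP^1(k)$ be represented by a primitive $\x$ with $F(\x)\ne0$. For $\sigma>1$,
\[Z_{x,\ve}(s):=\int\kappa_\ve(u)\sum_{\substack{P\in S(k)\\ \pi(P)=x}}H(uP)^{-s}du=\sum_{\xi\in\Xi}\hat\kappa_\ve(\xi)R(s,\xi)I(\x)h(F(\x)),\]
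where
\[R(s,\xi)=\frac{L^\Sigma(s,\psi)}{2L^\Sigma(1,\eta)\zeta^\Sigma(2s)}.\]
\end{lemma}
\begin{proof}
The Tamagawa number of $T$ is $2$ by \cite{On}. In other words, $T(\Ad)/T(k)$ has volume $2$ for the measure
\[\nu=L^\Sigma(1,\eta)^{-1}\prod_{v\in\Sigma}\nu_v\prod_{v\notin\Sigma}L_v(1,\eta)\nu_v.\]
The function $u\mapsto\sum_PH(uP)^{-s}$ is defined on this quotient. Since $\xi$ is trivial on $K^*$, its integral against $\xi$ unfolds to $\int_{C_{F(\x)}(\Ad)}H^{-s}\xi\,d\nu$. This remains true if the conic has no rational point, for then it has no adelic point. By lemma~\ref{local} the integral converges absolutely and equals $2R(s,\xi)I(\x)h(F(\x))$. It remains to expand the image of $\kappa_\ve$ on $T(\Ad)/T(k)U$ in its absolutely convergent Fourier series.
\end{proof}

For $\xi\neq1$, the convexity bound shows that $R(s,\xi)$ is holomorphic and $O(|s|^A|\xi|^A)$ in our strip. The same holds for $(s-1)R(s,1)$, and
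\begin{equation}\label{resR}
\res_{s=1}R(s,1)=\frac{\varrho}{2\zeta^\Sigma(2)}.
\end{equation}

\subsection{The base}
Put $d^*\mu_v=d\mu_v/|\mu_v|_v$. For $v\in\Sigma$ choose a smooth compactly supported $w_v\ge0$ on $k_v^2\setminus0$ with $\int w_v(\mu_v\x)d^*\mu_v=1$ for all $\x\neq0$. Put $w=\prod w_v$ and $\Phi=wI$. The set $\PP^1(k)$ is the set of primitive vectors modulo $\fo_\Sigma^*$. So \eqref{homog} gives, for $\sigma>1$,
\begin{equation}\label{unfold}
\sum_xI(\x)h(F(\x))=\int_{k_\Sigma^*/\fo_\Sigma^*}|\mu|_\Sigma^{2s}\xi(\mu)^{-m}\UU(\mu)\,d^*\mu,
\end{equation}
where
\[\UU(\mu)=\sideset{}{^*}\sum_\x\Phi(\mu\x)h(F(\x)).\]
The sum $\UU(\mu)$ vanishes when $|\mu|_\Sigma$ is large. By the class number formula, $|\cdot|_\Sigma$ sends the measure on $k_\Sigma^*/\fo_\Sigma^*$ to $\varrho\,dt/t$.

The expected value of $\UU(\mu)$ is $\UU_0(\mu)=0$ if $\xi\ne1$, and
\[\UU_0(\mu)=\fS(s)\int_{k_\Sigma^2}\Phi(\mu\x)\prod_i\bigl(1+\eta_\Sigma(F_i(\x))\bigr)d\x\]
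if $\xi=1$, where
\[\fS(s)=\prod_iL^\Sigma(1,\eta_i)\prod_{v\notin\Sigma}\Bigl(\prod_iL_v(1,\eta_i)^{-1}\int_{\|\x\|_v=1}h_v(F(\x))\,d\x\Bigr).\]
Each factor of the product over $v$ is $1+O(q_v^{-7/4})$, so $\fS$ is holomorphic and bounded.

\section{Exchanging primes}\label{s.exch}

\subsection{Correlations}
\begin{defi}
A \emph{correlation} of degree $e$ and length $l$ on a lattice $\Lambda$ is a function
\[g(z)=\int_G\prod_{i=1}^lf_i(x+P_i(z))\,dx.\]
Here $G$ is a compact abelian group with its probability measure, the $f_i$ are measurable with $|f_i|\le1$, and the maps $P_i:\Lambda\to G$ have vanishing $(e+1)$-fold differences.

A function on $\Lambda$ has \emph{mass} at most $Y$ if it is an integral of characters against a measure of total variation at most $Y$.

A \emph{$Y$-weight} is a smooth function on a real vector space of dimension at most $2d$, supported in the ball of radius $Y$, whose derivatives of order at most $2d+1$ are bounded by $Y$.
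\end{defi}

Products of correlations are correlations, and a character is a correlation of degree $1$ and length $2$. A correlation of degree $1$ composed with a quadratic map has degree $2$. All the lengths that occur below are bounded in terms of $r$.

Mass is submultiplicative. It does not increase under pull-back by a homomorphism, or under extension by zero from a sublattice. The indicator of a coset has mass $1$, and that of a cube of side $Z\ge2$ in $\ZZ^j$ has mass $O((\log Z)^j)$.

Write $\Delta_t\phi(z)=\phi(z+t)\overline{\phi(z)}$.

\begin{lemma}\label{pet}
Let $g$ be a correlation of degree $2$ and length $l$ on $\ZZ^j$. There is an integer $J\ge1$, depending only on $l$, such that every function $\phi$ supported in $[-Z,Z]^j$, with $Z\ge1$, satisfies
\[\Bigl|Z^{-j}\sum_z\phi(z)g(z)\Bigr|^{2^J}\ll Z^{-j(J+1)}\sum_{z,t_1,\dots,t_J}\Delta_{t_1}\cdots\Delta_{t_J}\phi(z).\]
\end{lemma}
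\begin{proof}
Partition the $P_i$ into blocks, of sizes $l_1,\dots,l_b$, so that two maps in one block differ by a map of degree at most $1$. At the start we take singletons. Translating $x$, we may suppose that $P_1=0$ lies in the first block. Cauchy's inequality in $x$ removes $f_1$ and gives
\[\Bigl|\sum_z\phi(z)g(z)\Bigr|^2\le\sum_t\sum_z\Delta_t\phi(z)\int_G\prod_{i\ge2}f_i(x+P_i(z+t))\overline{f_i(x+P_i(z))}\,dx.\]
In the first block $P_i(z+t)-P_i(z)$ does not depend on $z$, so the two factors with index $i$ merge into one. In the other blocks this difference has degree at most $1$. For each $t$ the integral is therefore a correlation with blocks of sizes $l_1-1,2l_2,\dots,2l_b$.

We conclude by H\"older's inequality in $t$ and induction on $(b,l_1)$, ordered lexicographically. For the empty product the assertion holds with $J=1$.
\end{proof}

\begin{lemma}\label{restrict}
There is $\delta_0>0$, depending only on $l$ and $d$, with the following property. Let $g$ be as in lemma~\ref{pet}, with $j\le 2d$. Let $Y\ge2$, let $W$ be a $Y$-weight, and let $\chi$ be a function on $\ZZ^j$ bounded by $1$ and periodic modulo an integer at most $Y$. Put
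\[\Theta(\Lambda)=\sum_{z\in\Lambda}W(z/Z)\chi(z)g(z).\]
Let $\Lambda$ run through a family of subgroups of $\ZZ^j$ of prime index $p_\Lambda\in[P,2P]$, each index occurring at most $2d$ times. If $2\le P\le Z^{\delta_0}$, then
\[\sum_\Lambda\bigl|p_\Lambda\Theta(\Lambda)-\Theta(\ZZ^j)\bigr|\ll Y^AZ^jP^{1-\delta_0}.\]
\end{lemma}
\begin{proof}
We may assume that the indices are distinct, and write $\Lambda_p$ for the subgroup of index $p$. By Fourier inversion $W(z/Z)\chi(z)$ has mass $O(Y^A)$. We absorb the characters in $g$ and replace $Z$ by $YZ$. It is then enough to show that $\sum\phi g\ll Z^jP^{1-\delta_0}$ for
\[\phi=1_{[-Z,Z]^j}\sum_pc_pe_p,\qquad e_p=p1_{\Lambda_p}-1,\qquad|c_p|\le1.\]

Apply lemma~\ref{pet} and expand. A prime $p_\omega$ is attached to each $\omega\in\{0,1\}^J$, and we must sum $\prod_\omega e_{p_\omega}(z+\omega\cdot t)$ over a convex set of diameter $O(Z)$. The summand has size and period $O(P^A)$. We may thus replace it by its mean, with a total normalised error $O(P^A/Z)$.

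The mean factors over the distinct primes. A prime attached to a single vertex contributes $0$. Suppose that $p$ is attached to $e\ge2$ vertices. Any two of the forms $z+\omega\cdot t$ are independent modulo $p$, while $|e_p|$ is at most $p$ and has mean at most $2$. So $p$ contributes at most $4p^{e-2}$.

There are $O(P^b)$ tuples with $b$ distinct primes, and each has mean $O(P^{2^J-2b})$. The right side in lemma~\ref{pet} is therefore $O(P^{2^J-1}+P^A/Z)$, which suffices.
\end{proof}

For a finitely supported function $\phi$ on $\fo$ put
\[\|\phi\|=\sup_g\Bigl|\sum_n\phi(n)g(n)\Bigr|,\]
where $g$ runs over correlations of degree $1$ and length at most $2r+1$.

\begin{lemma}\label{neumann}
Let $X,Y\ge2$. Let $M_1,\dots,M_l$, with $2\le l\le2r$, be pairwise non-proportional linear forms on $k^2$, whose coefficients have size and denominator at most $Y$. Let $\phi_1,\dots,\phi_l$ be functions on $k$ supported in $\{n\in\fo:|n|\le YX^{1/d}\}$. If $\chi$ has mass at most $Y$, then
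\[\sum_{\x\in\fo^2}\chi(\x)\prod_{i=1}^l\phi_i(M_i(\x))\ll Y^AX\|\phi_1\|\prod_{i\ge2}\sup|\phi_i|.\]
\end{lemma}
\begin{proof}
We may assume that $\chi$ is a character and that $|\phi_i|\le1$ for $i\ge2$. Take $n=M_1(\x)$ and $x=M_2(\x)$ as variables. The pairs $(n,x)\in\fo^2$ which occur form a sublattice. The extension of $\chi$ by zero is an average of characters $\chi_1(n)\chi_2(x)$, and we absorb $\chi_2$ in $\phi_2$.

For $i\ge2$ write $M_i=b_i(x+c_in)$ with $b_i\ne0$. Choose a positive integer $q\ll Y^A$ with all $qc_i\in\fo$, and put $f_i(y)=\phi_i(b_iy)$ on $q^{-1}\fo$. For a suitable integer $q'\ll Y^AX^{1/d}$, all the arguments and supports concerned inject into $G=q^{-1}\fo/q'\fo$. For $n$ in the support of $\phi_1$, the sum over $x$ is then $\sharp G\ll Y^AX$ times a correlation of degree $1$ and length $l-1$. Its product with $\chi_1$ has length $l+1$.
\end{proof}

\subsection{Two estimates}
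Let $X,Y\ge2$, and let $\fb$ be an integral ideal with $\N\fb\le Y$. Let $W$ be a $Y$-weight on $k_\infty$ which vanishes whenever some coordinate has modulus less than $1/Y$. Put $W_X(n)=W(n/X^{1/d})$.

\begin{prop}\label{cusp}
If $\xi\ne1$ and $\phi(n)=W_X(n)\lambda(n\fb^{-1})$, then $\|\phi\|\ll(Y|\xi|)^AX^{1-\delta}$.
\end{prop}
\begin{proof}
By the divisor bound we may assume that $X$ is large and that $Y|\xi|$ is less than a small power of $X$. For a correlation $g$ of degree $1$ we must bound
\[\Theta=\sum_{n\fo=\fb\N_{K/k}\fA}W_X(n)g(n)\xi(\fA).\]
Let $\Theta_\fP$ be the part of this sum with $\fP\mid\fA$. Here $\fP$ runs over the primes of $K$ of absolute degree $1$ with norm in $[P,2P]$, and $P=X^{\delta_0/2d}$.

The group $K^*$ acts by $(n,\fA)\mapsto(nz\bar z,z\fA)$ on the solutions of $n\fo=\fb\N_{K/k}\fA$ with $\fA$ fractional. The stabiliser is the group $\mathcal E$ of units of relative norm $1$. There are $O(1)$ orbits. Each contains a pair $(n_0,\fC^{-1})$, with $n_0$ balanced and $\fC$ in a fixed finite set of integral ideals prime to $\Sigma$.

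By the unit theorem $\mathcal E$ is discrete and cocompact in $T(k_\infty)$. So there is a smooth compactly supported $\Omega$ on $T(k_\infty)$ with $\sum_{e\in\mathcal E}\Omega(e^2u)=1$ for all $u$. The contribution of an orbit is
\[\sum_{z\in\fC}\Omega(z/\bar z)W_X(n_0z\bar z)\,\xi(z\fC^{-1})\,g(n_0z\bar z).\]
Since $z^2=z\bar z\cdot z/\bar z$, all the conjugates of $z/X^{1/2d}$ have modulus between $Y^{-A}$ and $Y^A$. The factor $\xi(z\fC^{-1})$ is $\xi_\infty(z)^{-1}$ times a function of bounded period. So the summand is the product of a $(Y|\xi|)^A$-weight in $z/X^{1/2d}$, a periodic function and a correlation of degree $2$. Lemma~\ref{restrict}, applied to the subgroups $\fP\fC$, gives
\[\sum_\fP|\N\fP\,\Theta_\fP-\Theta|\ll(Y|\xi|)^AXP^{1-\delta_0}.\]
Replacing $\fA$ by $\fA\bar\fP\fP^{-1}$ does not change its norm. Hence $\Theta_\fP=\psi(\fP)\Theta_{\bar\fP}$, and
\[|\Theta|\sum_\fP|1-\psi(\fP)|\ll(Y|\xi|)^AXP^{1-\delta_0}.\]

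It remains to see that the sum on the left is $\gg P/(\log P)^3$. For the finitely many $\xi$ of finite order this follows from Chebotarev's theorem. For the others, the convexity bound gives
\[\sum_{\N\fA\le2P}\psi(\fA)^e\ll(|e||\xi|)^AP^{1-\delta}\qquad(e\in\ZZ,\ e\ne0).\]
By the Erd\H os--Tur\'an inequality, only $O(P/(\log P)^2)$ of these ideals satisfy $|1-\psi(\fA)|\le(\log P)^{-2}$. As there are $\gg P/\log P$ primes $\fP$, the claim follows.
\end{proof}

\begin{prop}\label{eis}
Fix $\theta>0$. Let $V_0$ be smooth and supported in $[X^{\theta/2},X^{2/3}]$, with $(t\frac d{dt})^jV_0\ll_j1$ for all $j$. If
\[\phi(n)=W_X(n)\sum_{\fb\fd\mid n}\eta(\fd)V_0(\N\fd),\]
then $\|\phi\|\ll Y^AX^{1-\delta}$, where $\delta$ depends on $\theta$.
\end{prop}
\begin{proof}
We may assume that $X$ is large and $Y\le X^{1/12}$. After a smooth dyadic partition, we must bound
\[\Theta(D)=\sum_\fd\eta(\fd)V_1(\N\fd/D)G(\fd),\qquad G(\fd)=\sum_{n\in\fb\fd}W_X(n)g(n),\]
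for $X^{\theta/2}\ll D\ll X^{2/3}$. Here $V_1$ is supported in $[\frac12,2]$ and has bounded derivatives. Let $\fp$ run over the primes of $k$ of degree $1$ with norm in $[P,2P]$, where $P$ is a sufficiently small fixed power of $X$. Let $\Theta_\fp$ be the part of $\Theta(D)$ with $\fp\mid\fd$. We evaluate it in two ways.

First restrict $\fd$ to an ideal class. Write $\fd=z\fc^{-1}$ with $z\in\fc$, and $n=ze$ with $e\in\fb\fc^{-1}$. A smooth partition of unity for the units allows us to take $z$ balanced. There are then $O(Y^AX/D)$ values of $e$. For each of them, the summand is the product of a $Y^A$-weight in $z/D^{1/d}$, a function of bounded period, and the correlation $g(ze)$. Lemma~\ref{restrict} gives
\begin{equation}\label{way1}
\sum_\fp|\N\fp\,\Theta_\fp-\Theta(D)|\ll Y^AXP^{1-\delta_0}.
\end{equation}

Secondly, we have $\Theta_\fp=\eta(\fp)\sum_\fd\eta(\fd)V_1(\N\fd\,\N\fp/D)G(\fd\fp)$. Write $\fb\fd$ as a balanced multiple of a fixed ideal, and apply lemma~\ref{restrict} to this lattice with $Z=(X/\N(\fb\fd))^{1/d}$. We get
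\[\sum_\fp|\N\fp\,G(\fd\fp)-G(\fd)|\ll Y^AXP^{1-\delta_0}/\N\fd.\]
Summing over $\N\fd\asymp D/P$ and comparing with \eqref{way1}, we obtain
\begin{equation}\label{way2}
\sum_\fp\bigl|\Theta(D)-\eta(\fp)\Theta(D/\N\fp)\bigr|\ll Y^AXP^{1-\delta_0}.
\end{equation}

We now use Chebotarev's theorem in short intervals \cite{BO}. For every small enough $\delta_1>0$, each value $\pm1$ of $\eta(\fp)$ is taken by $\gg P^{1-\delta_1}/\log P$ primes with $P<\N\fp\le P+P^{1-\delta_1}$. We take $\delta_1\le\delta_0/2$. Since $G(\fd)\ll Y^AX/\N\fd$, these primes satisfy
\[\Theta(D/\N\fp)=\Theta(D/P)+O(Y^AXP^{-\delta_1}).\]
By \eqref{way2}, both $\Theta(D)+\Theta(D/P)$ and $\Theta(D)-\Theta(D/P)$ are $O(Y^AXP^{-\delta_1}\log P)$. Adding them completes the proof.
\end{proof}

\section{Estimating $\UU(\mu)$: an upper bound}\label{s.upper}

\subsection{Cells}
Let $|\mu|_\Sigma=1/X$ with $X$ large, and put $\LL=\log X$. Modulo $\fo_\Sigma^*$ we may write $\mu=\mu_0X^{-1/d}$, where $\mu_0$ lies in a fixed compact set and the second factor acts at the infinite places only. Multiplying this compact set by a fixed $\Sigma$-unit, we may arrange that the vectors in $\UU(\mu)$ lie in $\fo^2$. They satisfy $|\x|\ll X^{1/d}$, and the product formula gives $\Phi^+(\mu\x)\ll\LL^A$. For each fixed $C$ we have
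\begin{equation}\label{moment}
\sum_{\substack{|\x|\ll X^{1/d}\\F(\x)\neq0}}\tau(F(\x))^C\ll X^2\LL^A.
\end{equation}
Indeed H\"older's inequality reduces this to the moments of the divisor functions of $k$ and $M$, and an ideal has $O(\LL^A)$ generators of the relevant size.

Let $Y$ be large, but less than a small power of $X$. Partition $k_\Sigma^2$ into \emph{cells}. A cell is the product of a half-open cube of side $X^{1/d}Y^{-2}$ in $k_\infty^2$, with respect to a basis of $\fo^2$, and balls of radius $Y^{-2}$ at the finite places. We keep only the $O(Y^A)$ cells which meet the support of $w(\mu\,\cdot)$. A cell $\CC$ has volume $|\CC|\gg X^2Y^{-A}$ and contains $O(|\CC|)$ points of $\fo^2$. Its indicator on $\fo^2$ has mass $O(\LL^A)$.

We call $\CC$ \emph{good} if $|F(\mu\x)|_v\ge1/Y$ for all $\x\in\CC$ and all $v\in\Sigma$. As $F$ has simple roots, the other cells have total volume $O(X^2Y^{-\delta})$. By \eqref{moment} and Cauchy's inequality, they contribute $O(X^2\LL^AY^{-\delta})$ to any sum with terms $O(\LL^A\tau(F(\x))^A)$.

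\begin{lemma}\label{cells}
Let $\CC$ be a good cell.
\begin{enumerate}
\item[(a)] The signs $\epsilon_i=\eta_\Sigma(F_i(\x))$ are constant on $\CC$. For $\x\in\CC\cap\fo^2$, the $\Sigma$-part of $F_i(\x)\fo$ is constant, of norm $O(Y^A)$. Moreover $\eta((F_i(\x))')=\epsilon_i$, and $\N(F_i(\x))'=N_i(1+O(1/Y))$ for a number $N_i$ with $Y^{-A}\ll N_i/X^{\deg F_i}\ll1$.
\item[(b)] On $\CC$, the function $\Phi(\mu\x)$ varies by $O(|s||\xi|Y^{-1/2})$, and $\Phi^+(\mu\x)$ varies by a bounded factor.
\end{enumerate}
\end{lemma}
\begin{proof}
At each place of $\Sigma$, the number $F_i(\mu\x)$ has size $\gg1/Y$ and varies by $O(Y^{-2})$. This gives (a), by the product formula and reciprocity. It also gives the assertion about $\Phi^+$.

For $\x,\x'\in\mu\CC$ we have $F(\x')=z^2F(\x)$, where $z\in k_\Sigma$ is within $O(1/Y)$ of $1$ at each place. Substitute $y\mapsto zy$ in $I_v(\x')$. At a finite place the integrand is unchanged, since $Y$ is large. At an infinite place the points $(\x,y)$ and $(\x',zy)$ have lifts at distance $O(1/Y)$ in a fixed compact part of the variety \eqref{torsor}. So the integrand changes by $O(|s||\xi|/Y)$ times its modulus. Now use \eqref{logs} and the smoothness of $w$.
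\end{proof}

Let $\rho_i(\fe)$ be the number of zeros of $F_i$ in $\PP^1(\fo/\fe)$. For a family $\boldsymbol\fe=(\fe_i)$ of pairwise coprime ideals prime to $\Sigma$, put
\[\rho(\boldsymbol\fe)=\frac1{\zeta^\Sigma(2)}\prod_i\frac{\rho_i(\fe_i)}{\N\fe_i}\prod_{v\mid\fe_i}\Bigl(1+\frac1{q_v}\Bigr)^{-1}.\]
Put $\rho(\boldsymbol\fe)=0$ if they are not pairwise coprime. This is the measure of the primitive vectors in $\prod_{v\notin\Sigma}\fo_v^2$ with $\fe_i\mid F_i(\x)$ for all $i$. If $Q=1$ we set $\fe_0=\fo$.

\begin{lemma}\label{lattice}
If $\N\fe_0\le X^{3/2}$, the number of primitive $\x$ in a good cell $\CC$ with $\fe_i\mid F_i(\x)$ for all $i$ is
\[|\CC|\rho(\boldsymbol\fe)+O\Bigl(\bigl(Y\N(\fe_1\cdots\fe_r)\bigr)^A\frac{X^{2-\delta}}{\N\fe_0}\Bigr).\]
\end{lemma}
\begin{proof}
For primitive $\x$, the condition $\fe_0\mid Q(\x)$ says that $\iota(\x)$ lies in exactly one of $\rho_0(\fe_0)$ ideals of $M$ of relative norm $\fe_0$. Fix one of them; there is nothing to fix if $Q=1$. Detect primitivity by M\"obius inversion over the ideals $\fl\mid\x$ prime to $\Sigma$.

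Let $c>0$ be small. The ideals with $\N\fl>X^c$ contribute
\[\ll\sum_{\N\fl>X^c}\frac{X^2\N(\fl+\fe_0)}{\N\fe_0\,(\N\fl)^2}\ll\frac{\tau(\fe_0)X^{2-c}}{\N\fe_0},\]
both to the count and to the main term. For each other $\fl$ we count the points of a lattice coset in a cube. The lattice has index $\gg\N\fe_0$, and a basis of size at most $X^{1/d}\Delta$, where
\[\Delta\ll\bigl(Y\N(\fl\fe_1\cdots\fe_r)\bigr)^AX^{-1/4d}.\]
The error is thus $O(\Delta X^2/\N\fe_0)$, and we sum over $\fl$.
\end{proof}

\subsection{Multiplicative functions}
The next lemma is proved by the method of Erd\H os and Shiu \cite{Sh}. It is needed only when $Q\ne1$.

\begin{lemma}\label{shiu}
Suppose that $Y$ is a fixed power of $\LL$. Let $f_i\ge0$ be multiplicative, with $f_i(v^e)\le(e+1)^C$. For every good cell,
\[\sideset{}{^*}\sum_{\x\in\CC}\prod_if_i(F_i(\x))\ll_C|\CC|\exp\Bigl(\sum_i\sum_{\substack{v\notin\Sigma\\ q_v\le X}}\frac{\rho_i(v)(f_i(v)-1)}{q_v}\Bigr).\]
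\end{lemma}
\begin{proof}
The right side is $\gg X^2\LL^{-A}$. Let $D$ be a fixed power of $X$, so small that the errors in lemma~\ref{lattice}, summed over all moduli of norm at most $D^3$, are $O(X^{2-\delta})$.

Factor $(F(\x))'$ into prime powers, in increasing order of the primes. Let $\fa$ be the longest initial product of norm at most $D$. Write $\fa=\prod\fa_i$ with $\fa_i\mid F_i(\x)$. Let $u\ge2$ be the least integer such that all the remaining primes have norm greater than $D^{1/u}$. These primes contribute at most $A^u$ to the summand. If $u\ge3$, the primes dividing $\fa$ and the next prime have norm at most $D^{1/(u-1)}$.

Let $b$ be a large constant. Suppose that $u\ge3$, and that $\N\fa\le D^{1/2}$ or $D^{1/u}\le e^{4b}$. Then $F(\x)$ is divisible by some $v^j$ with $j\ge2$ and $D^c<q_v^j\le D$, where $c=c(b)>0$. By lemma~\ref{lattice} and the divisor bound, such $\x$ are negligible.

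Now fix $u$ and the $\fa_i$. The value $F(\x)$ has no prime factor $v\nmid\fa$ outside $\Sigma$ with $q_v\le D^{1/u}$. By an upper bound sieve, the number of $\x$ is
\[\ll|\CC|\,u^{2m}\exp\Bigl(-\sum_i\sum_{q_v\le X}\frac{\rho_i(v)}{q_v}\Bigr)\prod_i\frac{\rho_i(\fa_i)}{\N\fa_i}\prod_{v\mid\fa}\Bigl(1+\frac{4m}{q_v}\Bigr),\]
apart from negligible remainders. Multiply by $A^u\prod f_i(\fa_i)$ and sum over the $\fa_i$. For $u=2$ the Euler product gives the stated bound.

For $u\ge3$ we first insert the factor $(\N\fa/D^{1/2})^t\ge1$, where $t=bu/\log D\le\frac14$. This increases the Euler product over $q_v\le D^{1/(u-1)}$ by a factor $O_b(1)$, and gains $e^{-bu/2}$. The sum over $u$ converges if $b$ is large.
\end{proof}

Since $\eta_i$ is non-trivial, the series $\sum_v\rho_i(v)\eta(v)/q_v$ converges. We take $f_i=h^+$ and let $Y$ be a large power of $\LL$. Summing over the cells, and using the local integrability of $\Phi^+$, we get
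\begin{equation}\label{upper}
\sideset{}{^*}\sum_\x w(\mu\x)\Phi^+(\mu\x)h^+(F(\x))\ll X^2.
\end{equation}

\section{Estimating $\UU(\mu)$: an asymptotic formula}\label{s.asymp}

\begin{prop}\label{asymp}
Let $|\mu|_\Sigma=1/X$, with $X\ge3$.
\begin{enumerate}
\item[(a)] If $Q=1$, then $\UU(\mu)=\UU_0(\mu)+O(|s|^A|\xi|^AX^{2-\delta})$.
\item[(b)] If $Q\ne1$, $s=1$ and $\xi=1$, then $\UU(\mu)=\UU_0(\mu)+O(X^2\log\log X/\log X)$.
\end{enumerate}
\end{prop}

The proof fills this section. We may assume that $X$ is large. Call an error \emph{acceptable} if its sum over all cells is
\[\ll|s||\xi|X^2\LL^AY^{-\delta}+(Y|\xi|)^AX^{2-\delta}.\]
In case (a) we take for $Y$ a small power of $X$, and in case (b) a large power of $\LL$. Acceptable errors are then within the stated bounds.

For a good cell put
\[\UU(\CC)=\sideset{}{^*}\sum_{\x\in\CC}\prod_ih(F_i(\x)),\qquad\UU_0(\CC)=1_{\xi=1}\,\fS(s)|\CC|\prod_i(1+\epsilon_i),\]
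and choose a point $\x_\CC\in\CC$. We use lemma~\ref{cells}, the bound \eqref{moment}, and the fact that $\Phi^+$ is locally square integrable. They show that, up to an acceptable error, $\UU(\mu)-\UU_0(\mu)$ is
\begin{equation}\label{tocells}
\sum_{\CC\text{ good}}\Phi(\mu\x_\CC)\bigl(\UU(\CC)-\UU_0(\CC)\bigr).
\end{equation}

On a good cell we may multiply any function of $L_i(\x)$ by a factor $W_X(L_i(\x))=1$. Here $W$ is as in section~\ref{s.exch}, with a power of $Y$ in place of $Y$. We do so whenever we apply lemma~\ref{neumann}.

\subsection{Non-trivial characters}\label{ss.cusp}
Let $Q=1$ and $\xi\ne1$. Detect primitivity by M\"obius inversion over $\fl\mid\x$, and truncate at $\N\fl\le Y$. This affects $O(X^2/Y)$ vectors in all, so the error is acceptable by \eqref{moment}. The resulting weight, multiplied by $1_\CC$, has mass $O(Y\LL^A)$. Next we have
\begin{equation}\label{trunc}
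h(\fn)=\sum_{\N\fb\le Y}\gamma(\fb)\lambda(\fn\fb^{-1})+O(\tau(\fn)^2Y^{-1/2}).
\end{equation}
Use this for $\fn=(L_1(\x))'$, and absorb the constant $\Sigma$-part of $L_1(\x)$ in $\fb$. Lemma~\ref{neumann}, proposition~\ref{cusp} and the divisor bound show that $\UU(\CC)$ is acceptable.

\subsection{Shortening the divisor sums}
From now on $\xi=1$, so that $\lambda=1*\eta$. Fix a smooth $V$ on $\RR$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[2,\infty)$, with $V(t)+V(1/t)=1$ for $t>0$. Passing to complementary divisors gives
\[\lambda(\fn)=(1+\eta(\fn))\sum_{\fd\mid\fn}\eta(\fd)V\bigl(\N\fd/\sqrt{\N\fn}\bigr).\]
Let $\theta>0$ be a small constant, to be fixed in section~\ref{ss.main}. Define
\begin{align*}
h_i^\flat(n)&=(1+\epsilon_i)\sum_{\N\fb\le Y}\gamma(\fb)\sum_{\fb\fd\mid n}\eta(\fd)V\bigl(\N\fd\sqrt{\N\fb/N_i}\bigr),\\
h_i^\sharp(n)&=(1+\epsilon_i)\sum_{\N\fb\le Y}\gamma(\fb)\sum_{\fb\fd\mid n}\eta(\fd)V\Bigl(\frac{\log\N\fd}{\theta\LL}\Bigr).
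\end{align*}
We have $\eta=1$ on the support of $\gamma$. So \eqref{trunc} and lemma~\ref{cells}(a) give, for $\x\in\CC$,
\begin{equation}\label{flat}
h(F_i(\x))=h_i^\flat(F_i(\x))+O(\tau(F(\x))^2Y^{-1/2}).
\end{equation}
For $i\ge1$, the difference of the two cut-offs satisfies the hypothesis of proposition~\ref{eis}. Hence
\begin{equation}\label{small}
\|W_X(h_i^\flat-h_i^\sharp)\|\ll Y^AX^{1-\delta}.
\end{equation}

We shall compare $\UU(\CC)$ with
\[\UU^\sharp(\CC)=\sideset{}{^*}\sum_{\x\in\CC}h(Q(\x))\prod_{i=1}^rh_i^\sharp(L_i(\x)).\]
For this, put
\[G(\x)=1_\CC(\x)\Bigl(\prod_{i=1}^rh_i^\flat(L_i(\x))-\prod_{i=1}^rh_i^\sharp(L_i(\x))\Bigr).\]
The bracket telescopes into $r$ products, each with a factor $h_i^\flat-h_i^\sharp$. If $Q=1$, we treat primitivity as in section~\ref{ss.cusp}. Then \eqref{flat}, \eqref{small} and lemma~\ref{neumann} show that $\UU(\CC)-\UU^\sharp(\CC)$ is acceptable.

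\subsection{The quadratic factor}
\begin{lemma}\label{quad}
In case (b), $\UU(\CC)-\UU^\sharp(\CC)$ is the sum of an acceptable error and $O(|\CC|\log\LL/\LL)$.
\end{lemma}
\begin{proof}
Let $P_0$ be a large fixed power of $Y$, and $P_1$ a small fixed power of $X$. Call a prime \emph{medium} if its norm lies in $(P_0,P_1]$.

Consider first the $\x$ for which $Q(\x)$ has no medium prime factor. Apply lemma~\ref{shiu}, with $f_0$ equal to $0$ on powers of medium primes and to $h^+$ on other prime powers. These $\x$ contribute
\[\ll|\CC|\exp\Bigl(-\sum_{v\text{ medium}}\frac{\rho_0(v)(1+\eta(v))}{q_v}\Bigr)\ll|\CC|\frac{\log P_0}{\log P_1}\ll|\CC|\frac{\log\LL}{\LL}\]
to $\UU(\CC)$. For $\UU^\sharp(\CC)$, put $z=(1+it)/\LL$ and $\lambda_z(\fn)=\sum_{\fd\mid\fn}\eta(\fd)\N\fd^{-z}$. Mellin inversion gives, for every $C$,
\[h_j^\sharp(n)\ll_C\int_\RR(1+|t|)^{-C}\,(|\gamma|*|\lambda_z|)(n)\,dt.\]
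We have $|\lambda_z(v)|\le1+\eta(v)+\min(2,|z|\log q_v)$. The last term costs at most a fixed power of $2+|t|$ in lemma~\ref{shiu}. So the same bound holds for $\UU^\sharp(\CC)$.

For the remaining $\x$ we use \eqref{flat}. We regard $G$ as a function of $n=\iota(\x)\in\fo_M$, extended by zero. For an ideal $\fn$ of $M$, put $b(\fn)=0$ if $\fn$ is divisible by a prime of $k$ outside $\Sigma$. Otherwise let $b(\fn)$ be the value of $h$ on the part of $\N_{M/k}\fn$ prime to $\Sigma$. Let $\fp$ run over the medium primes of $M$ which have degree $1$ over $k$, and let $\omega(\fn)$ count those dividing $\fn$. We must bound
\[\sum_{\omega(n\fo_M)\ge1}b(n\fo_M)G(n).\]

Unless $Q(\x)$ is divisible by the square of a medium prime, the ideal $\fn=n\fo_M$ satisfies Ramar\'e's identity
\[1_{\omega(\fn)\ge1}\,b(\fn)=\sum_{\fp\fa=\fn}b(\fp)\frac{b(\fa)}{1+\omega(\fa)}.\]
There are $O(X^2/P_0)$ exceptions, and by \eqref{moment} they cost $O(X^2\LL^AP_0^{-1/2})$.

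Restrict $\fp$ to an ideal class and to a dyadic range $\N\fp\asymp P$. Write $\fp=\varpi\fc^{-1}$, with $\fc$ fixed and one balanced $\varpi$ for each $\fp$. Then $n=\varpi e$, where $e$ runs over $O(X^2/P)$ elements of $\fc^{-1}$. By Cauchy's inequality, the square of the modulus of our sum is
\begin{equation}\label{bilinear}
\ll\frac{X^2\LL^A}P\sum_{\varpi,\varpi'}\Bigl|\sum_{e\in\fc^{-1}}G(\varpi e)\overline{G(\varpi'e)}\Bigr|.
\end{equation}
Each $n$ has $O(\LL)$ prime factors. So the terms $\varpi=\varpi'$ contribute $O(X^4\LL^A/P)$, by \eqref{moment}.

Suppose that $\varpi\ne\varpi'$. We claim that the $2r$ forms $L_i(\iota^{-1}(\varpi e))$ and $L_j(\iota^{-1}(\varpi'e))$ in $e$ are pairwise non-proportional over $k$. Let $n_i$ span the kernel of $L_i\circ\iota^{-1}$. A proportionality would give $\varpi/\varpi'\in k^*n_i/n_j$. Compare the valuations at $\fp$ and at its conjugate over $k$. They differ for $\varpi/\varpi'$, and agree on $k^*n_i/n_j$ since $P_0$ is large. This proves the claim.

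Identify $\fc^{-1}$ with a sublattice of $\fo^2$ by a fixed multiple of $\iota^{-1}$. The forms then have coefficients of size $O(P)$ with bounded denominators, and the indicator functions have mass $O(\LL^A)$. By lemma~\ref{neumann} and \eqref{small}, the inner sum in \eqref{bilinear} is $O((YP)^AX^{2-\delta})$.

The total for the cell is thus $O(X^2\LL^AP_0^{-1/2}+(YP_1)^AX^{2-\delta})$. This is acceptable by our choice of $P_0$ and $P_1$.
\end{proof}

Since $\Phi^+$ is locally integrable, the second error in lemma~\ref{quad} contributes $O(X^2\log\LL/\LL)$ to \eqref{tocells}.

\subsection{The main term}\label{ss.main}
It remains to show that $\UU^\sharp(\CC)-\UU_0(\CC)$ is acceptable. If $Q\ne1$, replace $h(Q(\x))$ by $h_0^\flat(Q(\x))$, using \eqref{flat}. Open the divisor sums and apply lemma~\ref{lattice} with $\fe_i=\fb_i\fd_i$. We have $\N\fe_0\ll YX$, and $\N\fe_i\le YX^{2\theta}$ for $i\ge1$. The constants in lemma~\ref{lattice} do not depend on $\theta$, so we can fix $\theta$ small enough for the total error to be acceptable. We are left with
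\[|\CC|\prod_i(1+\epsilon_i)\sum_{\N\fb_i\le Y}\prod_i\gamma(\fb_i)\sum_{(\fd_i)}\rho\bigl((\fb_i\fd_i)_i\bigr)\prod_i\eta(\fd_i)V_i(\N\fd_i),\]
where $V_i$ is the cut-off in $h_0^\flat$ or in $h_i^\sharp$.

Comparing Euler factors, we find that
\[\sum_{(\fd_i)}\rho\bigl((\fb_i\fd_i)_i\bigr)\prod_i\frac{\eta(\fd_i)}{\N\fd_i^{z_i}}=E_{\boldsymbol\fb}(\mathbf z)\prod_iL^\Sigma(1+z_i,\eta_i).\]
For $\Re z_i\ge-\frac14$, the Euler product $E_{\boldsymbol\fb}$ converges absolutely and is $O(\prod_i\tau(\fb_i)^A/\N\fb_i)$. The Mellin transform of $V_i$ has a single pole, at $0$, with residue $1$. It decays rapidly, and carries a factor $O(X^{-\theta/8})$ on the line $\Re z=-\frac14$.

Move the contours in turn from $\Re z_i=1/\LL$ to $\Re z_i=-\frac14$. The inner sum becomes
\[E_{\boldsymbol\fb}(\mathbf 0)\prod_iL^\Sigma(1,\eta_i)+O\Bigl(X^{-\delta}\prod_i\frac{\tau(\fb_i)^A}{\N\fb_i}\Bigr).\]
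The sum over the $\fb_i$ can be completed with error $O(Y^{-1/4})$. The completed sum is $\fS(s)$, factor by factor, because $h=\gamma*\eta*1$. This proves proposition~\ref{asymp}.\qed

\section{Completing the count}

We need the following Tauberian statement.

\begin{lemma}\label{tauber}
Let $N$ and $N_\ve$, for $0<\ve\le1$, be non-decreasing functions vanishing near $0$, with $N(e^{-\ve}B)\le N_\ve(B)\le N(e^\ve B)$. Suppose that $Z_\ve(s)=\int t^{-s}dN_\ve(t)$ converges for $\sigma>1$, and that $(s-1)^2Z_\ve(s)$ is holomorphic and $O(b|s|^A\ve^{-A})$ for $1-\delta\le\sigma\le2$. Suppose also that the polar part at $s=1$ does not depend on $\ve$. Then there is $\delta'=\delta'(A,\delta)>0$ such that, for $B\gg1$,
\[N(B)=\res_{s=1}\frac{Z_1(s)B^s}s+O(bB^{1-\delta'}).\]
\end{lemma}
\begin{proof}
Let $g$ decrease smoothly from $1$ to $0$ on $[1,e^\ve]$. We may choose it so that its Mellin transform is $s^{-1}+O(\ve)$ near $s=1$, and $O_j(\ve^{-j}|s|^{-j-1})$ in the strip. The integral $\int g(t/B)dN_\ve(t)$ lies between $N(e^{-\ve}B)$ and $N(e^{2\ve}B)$. The polar coefficients are $O(b)$, as one sees by taking $\ve=1$. Mellin inversion and a shift of the contour give the formula with error $O(b\ve B\log(2+B)+b\ve^{-A}B^{1-\delta})$. Take for $\ve$ a small negative power of $2+B$.
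\end{proof}

The character $\eta_\Sigma$ is non-trivial on the subgroup $|\mu|_\Sigma=1$ of $k_\Sigma^*/\fo_\Sigma^*$. For $\xi=1$ we have
\[|\mu|_\Sigma^2\,\UU_0(\mu)=\fS(s)\sum_J\eta_\Sigma(\mu)^{\deg F_J}\int_{k_\Sigma^2}\Phi(\x)\eta_\Sigma(F_J(\x))\,d\x.\]
Its average over the $\mu$ of given norm is therefore $\fS(s)\fJ(s)$, where
\[\fJ(s)=\sum_{J\in\mathcal J}\int_{k_\Sigma^2}\Phi(\x)\eta_\Sigma(F_J(\x))\,d\x.\]
We now prove theorem~\ref{main} with $C_H(S)$ replaced by
\begin{equation}\label{const}
C=\frac{\varrho^2}{4\zeta^\Sigma(2)}\fS(1)\fJ(1).
\end{equation}
The $r$ points on degenerate fibres may be ignored.

\subsection{The case $Q=1$}
Put $Z_\ve=\sum_xZ_{x,\ve}$. This converges for $\sigma>1$, by lemma~\ref{poisson} and the divisor bound. By proposition~\ref{asymp}(a), the integral in \eqref{unfold} equals
\[1_{\xi=1}\frac{\varrho\,\fS(s)\fJ(s)}{2(s-1)}\]
plus a function which is holomorphic and $O(|s|^A|\xi|^A)$ for $\sigma\ge1-\delta$. Multiply by $\hat\kappa_\ve(\xi)R(s,\xi)$ and sum over $\xi$, using \eqref{decay}. We find that $(s-1)^2Z_\ve(s)$ is holomorphic and $O(|s|^A\ve^{-A})$ in this strip.

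Only $\xi=1$ contributes to the pole. Since $\hat\kappa_\ve(1)=1$, the polar part does not depend on $\ve$. Its leading coefficient is $C$, by \eqref{resR}. Lemma~\ref{tauber} now gives
\[N_{S,H}(B)=CB\log B+C'B+O(B^{1-\delta}).\]

\subsection{The case $Q\neq1$}
Here we apply lemma~\ref{tauber} to each fibre. For $x$ represented by a primitive $\x$, put $H_0(x)=\prod_{v\in\Sigma}\|\x\|_v$ and
\[b(x)=h^+(F(\x))\prod_{v\in\Sigma}\log\bigl(2+\|\x\|_v^{2m}/|F(\x)|_v\bigr).\]
If $w(\mu\x)\ne0$, then $|\mu|_\Sigma H_0(x)\asymp1$. Integrating \eqref{upper} over $|\mu|_\Sigma\asymp1/X$ therefore gives
\begin{equation}\label{bsum}
\sum_{X\le H_0(x)<2X}b(x)\ll X^2.
\end{equation}

The fibre over $x$ has no point of height at most $B$ unless $H_0(x)^2\le AB$. By lemma~\ref{poisson} and \eqref{homog}--\eqref{decay}, the function $(s-1)H_0(x)^{2s}Z_{x,\ve}(s)$ is holomorphic and $O(b(x)|s|^A\ve^{-A})$ for $\frac34\le\sigma\le2$. The residue $c_x$ of $Z_{x,\ve}$ at $s=1$ does not depend on $\ve$, and is $O(b(x)H_0(x)^{-2})$. By lemma~\ref{tauber} the fibre contains
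\[c_xB+O\bigl(b(x)(B/H_0(x)^2)^{1-\delta}\bigr)\]
points of height at most $B$. By \eqref{bsum} the errors add up to $O(B)$.

We unfold the sum of the $c_x$ as in \eqref{unfold}, and use \eqref{bsum} for the terms with $H_0(x)^2\asymp B$. With $s=1$ and $\xi=1$, this gives
\[\sum_{H_0(x)^2\le AB}c_x=\frac\varrho{2\zeta^\Sigma(2)}\int_{B^{-1/2}\le|\mu|_\Sigma\le1/3}|\mu|_\Sigma^2\,\UU(\mu)\,d^*\mu+O(1).\]
By proposition~\ref{asymp}(b), the right side is
\[C\log B+O\Bigl(1+\int_3^{\sqrt B}\frac{\log\log X}{\log X}\frac{dX}X\Bigr)=C\log B+O\bigl((\log\log B)^2\bigr).\]

\section{The constant}

The following proposition completes the proof of theorem~\ref{main}.

\begin{prop}
The constant \eqref{const} equals $C_H(S)$.
\end{prop}
\begin{proof}
Take $s=1$ and $\xi=1$. For $J\in\mathcal J$, the function $\eta_v(F_J(\x))$ depends only on the point of $S(k_v)$. It is the local invariant of the algebra $(a,F_J(x,1))$, written multiplicatively.

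In the coordinates $\x=\mu_v(x,1)$ we have $d\x=|\mu_v|_v^2\,d^*\mu_v\,dx$. By the homogeneity of $I_v$ and the choice of $w_v$, we get for $v\in\Sigma$
\[\int_{k_v^2}w_v(\x)I_v(\x)\eta_v(F_J(\x))\,d\x=\int_{S(k_v)}\eta_v(F_J)\,\omega_v.\]

Now let $v\notin\Sigma$. If $\|\x\|_v=1$, at most one $F_i(\x)$ is a non-unit. On $S(k_v)$ their product is a norm, so $\eta_v(F_J)=1$. We repeat the last computation, taking for $w_v$ the indicator of $\|\x\|_v=1$ multiplied by $\zeta_v(1)$. With lemma~\ref{local} it gives
\[\omega_v(S(k_v))=\frac{\zeta_v(1)^2}{\zeta_v(2)}\int_{\|\x\|_v=1}h_v(F(\x))\,d\x.\]

Comparing with \eqref{tam}, we obtain
\[\frac{\varrho^2}{\zeta^\Sigma(2)}\fS(1)\fJ(1)=\sum_{J\in\mathcal J}\int_{S(\Ad)}\prod_v\eta_v(F_J)\,\omega_H=\sharp\mathcal J\cdot\omega_H(S(\Ad)^{\Br}).\]
The last step uses lemma~\ref{geom}(c) and the orthogonality of the characters of $\mathcal J$. Since $\alpha(S)\beta(S)=\frac14\sharp\mathcal J$, the proposition follows.
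\end{proof}

\end{document}
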